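\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{defA}[thmA]{Definition}

\newcommand{\mc}{\mathcal}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\MCG}{\mathrm{MCG}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\e}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Homomorphisms to mapping class groups]{Makanin--Razborov diagrams for mapping class groups and acylindrically hyperbolic families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a finite parametrization, by a Makanin--Razborov diagram, of all homomorphisms from a finitely presented group to the mapping class group of a compact orientable surface. We also construct such a diagram, up to non-divergent homomorphisms, for every uniformly acylindrically hyperbolic family of groups, whether or not the family is equationally noetherian. The main tool is a construction of canonical representatives for arbitrary acylindrical actions.
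\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Given a finitely presented group $G$ and a family of groups $\mc G$, one would like to describe $\Hom(G,\mc G)$ by a finite amount of data. For free groups this is done by the Makanin--Razborov diagram \cite{Raz,KM,Sel1}, which obtains every homomorphism by alternating maps from a finite list with automorphisms of a few explicit kinds. Similar diagrams are known for the following targets:
\begin{enumerate}
\item hyperbolic groups \cite{Sel7,WR};
\item limit groups and toral relatively hyperbolic groups \cite{Ali,Gro};
\item free products, relative to their factors \cite{JS};
\item right-angled Artin groups \cite{CK}.
\end{enumerate}

Groves and Hull \cite{GH} posed the problem for uniformly acylindrically hyperbolic families. Their shortening argument applies to sequences of homomorphisms which diverge in the associated hyperbolic spaces. They used it to reduce the equationally noetherian property to non-divergent sequences. They also announced a diagram for equationally noetherian families, modulo non-divergent homomorphisms. This leaves two questions. Is there a diagram for an arbitrary family? And can the non-divergent homomorphisms be described in the main examples? We answer the first question for finitely presented $G$, and the second for mapping class groups.

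Mapping class groups have a topological motivation. If $\Sigma$ is closed of genus at least two, the conjugacy classes in $\Hom(G,\MCG(\Sigma))$ classify the oriented $\Sigma$--bundles over a connected finite complex with fundamental group $G$. A diagram therefore describes all surface bundles with a given base and fiber.

\begin{defA}
A \emph{resolution} from $G$ to $\Lambda$ is a sequence of homomorphisms of finitely generated groups
\[
G\xrightarrow{\ \pi_1\ }M_1\xrightarrow{\ \pi_2\ }\cdots\xrightarrow{\ \pi_r\ }M_r\xrightarrow{\ \pi_{r+1}\ }\Lambda ,
\]
together with finitely generated subgroups $A_i\le\Aut(M_i)$. We identify it with the set of all homomorphisms
\[
\pi_{r+1}\circ\alpha_r\circ\pi_r\circ\cdots\circ\alpha_1\circ\pi_1,\qquad \alpha_i\in A_i .
\]
\end{defA}

In our resolutions each $A_i$ is \emph{virtually modular} (Definition \ref{d:modular}). This means that it is induced by a finite index subgroup of a classical modular group, built from Dehn twists, mapping classes of $2$--orbifolds and automorphisms of virtually abelian groups.

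Let $\Sigma$ be a compact connected orientable surface of genus $g$ with $b$ boundary components and $p$ marked points, and put $\xi(\Sigma)=3g-3+b+p$. Mapping classes preserve orientation, fix the boundary pointwise, and may permute the marked points. Our main result is the following.

\begin{thmA}\label{t:MCG}
Suppose that $\xi(\Sigma)\ge1$ and that $G$ is finitely presented. Then $\Hom(G,\MCG(\Sigma))$ is the union of finitely many resolutions from $G$ to $\MCG(\Sigma)$ in which every $A_i$ is virtually modular.
\end{thmA}

No homomorphisms are left over, and there is no passage to a finite index subgroup of $G$ or of $\MCG(\Sigma)$. Each $A_i$ is attached to a subsurface of $\Sigma$, and the complexity of these subsurfaces does not increase along a resolution (Remark \ref{r:support}).

Unlike in the classical diagram, the $M_i$ need not be quotients of $G$. This cannot be avoided. For example, powers of two commuting Dehn twists give infinitely many embeddings of $\mathbb Z^2$ which are inequivalent under $\Aut(\mathbb Z^2)$ and conjugation.

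The proof allows coefficients, and so gives an analogue of Razborov's theorem. It applies in particular to the braid groups.

\begin{corA}\label{c:equations}
If $\xi(\Sigma)\ge1$, the solution set of any finite system of equations with coefficients in $\MCG(\Sigma)$ is the union of finitely many resolutions as in Theorem \ref{t:MCG}. In particular it has the form
\[
\{(\psi\theta(x_1),\dots,\psi\theta(x_n))\mid\theta\in\mc R\},
\]
where the $x_i$ lie in a finitely generated free group $F$, the map $\psi\colon F\to\MCG(\Sigma)$ is a homomorphism, and $\mc R$ is a rational subset of the monoid $\mathrm{End}(F)$.
\end{corA}

For a general family the elliptic subgroups can be arbitrary, so some non-divergent homomorphisms must remain. We show that nothing else does. Below, $\|\cdot\|$ is the scaling factor of \cite{GH}, recalled in Section \ref{s:prelim}.

\begin{thmA}\label{t:family}
Let $\mc G$ be a uniformly acylindrically hyperbolic family and let $G$ be finitely presented. There are a number $D$ and finitely many resolutions, with virtually modular $A_i$, from $G$ to finitely presented groups $\Lambda$, such that:
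\begin{enumerate}
\item each $\Lambda$ comes with a finite graph of groups decomposition with finite edge groups;
\item every $\rho\in\Hom(G,\mc G)$ equals $\psi\circ\phi$, where $\phi$ belongs to one of the resolutions and $\psi\in\Hom(\Lambda,\mc G)$ satisfies $\|\psi|_U\|\le D$ for each vertex group $U$ of $\Lambda$.
\end{enumerate}
\end{thmA}

Several partial results on $\Hom(G,\MCG(\Sigma))$ were known. Bowditch \cite{Bow09}, for surface groups, and Dahmani--Fujiwara \cite{DF}, for one-ended finitely presented groups, proved that the purely pseudo-Anosov copies of $G$ lie in finitely many conjugacy classes. Behrstock--Dru\c tu--Sapir \cite{BDS} proved that there are finitely many conjugacy classes of homomorphisms if $G$ has property (T). Sela \cite{SelHR} introduced higher rank Makanin--Razborov diagrams to study automorphisms of hierarchically hyperbolic groups. Ohana \cite{Oha} extended the methods of \cite{GH} to a class of such groups which excludes mapping class groups. We know of no earlier parametrization of all homomorphisms to a mapping class group.

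Our approach is to lift homomorphisms to virtually free groups. This idea is due to Rips--Sela \cite{RS}; see also Delzant \cite{Del} and, in the presence of torsion, Dahmani--Guirardel \cite{DG}. Their canonical representatives use local finiteness. In curve graphs it can be replaced by tight geodesics \cite{Bow09,DF}, and globally stable cylinders were obtained by Petyt--Spriano--Zalloum \cite{PSZ}. The construction given here uses only acylindricity. For mapping class groups we apply it to one orbit of subsurfaces at a time. Boundary twists then lead to central extensions, whose equations were studied over hyperbolic groups by Liang \cite{Lia}.

The paper is organized as follows. Section \ref{s:prelim} contains definitions and quoted results. In Section \ref{s:constants} we obtain diagrams with constants over virtually free groups. Canonical paths are constructed in Section \ref{s:paths}. We prove Theorem \ref{t:family} in Section \ref{s:family}, and Theorem \ref{t:MCG} and Corollary \ref{c:equations} in Section \ref{s:MCG}.

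\begin{rem}
We prove that the diagrams exist, and do not give an algorithm to compute them. Finite presentability of $G$ is used throughout. If $\mc G$ is equationally noetherian, a finitely generated group can be replaced by a finitely presented one with the same homomorphisms to $\mc G$, so Theorem \ref{t:family} then covers finitely generated groups as well.
\end{rem}

\section{Preliminaries}\label{s:prelim}

\subsection{Acylindrical actions}
Metric spaces are geodesic and actions are isometric. We write $(x|y)_v$ for the Gromov product, and choose the hyperbolicity constant $\delta\ge1$ so that $(x|z)_v\ge\min\{(x|y)_v,(y|z)_v\}-\delta$. The symbol $O(\delta)$ denotes a quantity bounded by a universal multiple of $\delta$. Fix $\eta>0$ with $e^{\eta\delta}\le2$. Frink's chain lemma \cite{Fri} gives, for any points $v,x_0,\dots,x_m$ with $m\geq 1$,
\begin{equation}\label{e:chain}
e^{-\eta(x_0|x_m)_v}\le4\sum_{j=1}^m e^{-\eta(x_{j-1}|x_j)_v}.
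\end{equation}

An action on $X$ is \emph{acylindrical} if for every $\e$ there are $R_\e$ and $N_\e$ such that at most $N_\e$ elements move both of two points at distance at least $R_\e$ by at most $\e$. In a \emph{uniformly acylindrically hyperbolic} family, each group comes with such an action on a $\delta$--hyperbolic space, and $\delta,R_\e,N_\e$ are the same for all of them. If $\phi$ is defined on a group with a fixed finite generating set $S$, put
\[
\|\phi\|=\inf_{x\in X}\max_{s\in S}d(x,\phi(s)x).
\]
If $\phi$ has finite image then $\|\phi\|=O(\delta)$ \cite[Lemma 2.2]{GH}.

\subsection{Groups of paths}
Let $\Gamma$ act on a connected simplicial graph with base vertex $*$. The \emph{group of paths} consists of the pairs $(\gamma,p)$, where $\gamma\in\Gamma$ and $p$ is a homotopy class of edge paths from $*$ to $\gamma*$. The product is
\[
(\gamma,p)(\gamma',p')=(\gamma\gamma',\,p\cdot\gamma p').
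\]
We write $\ev(\gamma,p)=\gamma$. The \emph{length} of $(\gamma,p)$ is the least length of a path in the class $p$.

This is the group of lifts of elements of $\Gamma$ to the universal cover of the graph. Suppose that vertex stabilizers are finite and that there are finitely many orbits of edges. Then, after barycentric subdivision, it is the fundamental group of a finite graph of finite groups, and so is virtually free.

\subsection{Modular automorphisms}
Let $\Theta$ be a hyperbolic group. We need the following results of Sela \cite{Sel7}, which Weidmann--Reinfeldt proved in the presence of torsion. For Dehn twists, QH vertex groups and natural extensions, see also \cite[Section 5]{GH}.

\begin{thm}[\cite{WR}]\label{t:WR}\
\begin{enumerate}
\item $\Theta$ is equationally noetherian.
\item Every $\Theta$--limit group is the fundamental group of a finite graph of groups with finite edge groups and with finite or one-ended vertex groups.
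\item A one-ended $\Theta$--limit group $U$ has a modular group $\Mod(U)\le\Aut(U)$, whose elements restrict to conjugations on finite subgroups. It is generated by the inner automorphisms and finitely many others. Each of these is a Dehn twist in a splitting over virtually abelian subgroups, or the natural extension of an automorphism of a virtually abelian or QH vertex group of such a splitting.
\item For such $U$ there are a finite set $\Phi_U\subset U\setminus\{1\}$ and a finite set of homomorphisms $U\to\Theta$ with the following property. After precomposition with an element of $\Mod(U)$, any homomorphism $U\to\Theta$ either kills an element of $\Phi_U$ or is conjugate to one in the finite set.
\end{enumerate}
\end{thm}

Part (4) is the shortening argument. If it failed, there would be a divergent sequence of short homomorphisms with trivial stable kernel; compare \cite[Theorem 5.29]{GH}.

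\begin{defn}\label{d:modular}
A pair $(L,A_0)$ with $A_0\le\Aut(L)$ is \emph{modular} if one of the following holds for some hyperbolic group $\Theta$.
\begin{enumerate}
\item $L$ is a $\Theta$--limit group and $U$ is a one-ended vertex group as in Theorem \ref{t:WR}(2). The group $A_0$ is generated by finitely many automorphisms which are conjugations on the other vertex groups and which restrict, up to conjugation, to generators of $\Mod(U)$.
\item $L=\langle\Theta,t_1,\dots,t_m\mid[t_i,F_i]=1\rangle$ with each $F_i\le\Theta$ finite. The group $A_0$ consists of the Dehn twists which fix $\Theta$ and send each $t_i$ to $t_iz_i$, where $z_i\in C_\Theta(F_i)$.
\end{enumerate}
A subgroup $A\le\Aut(M)$ is \emph{virtually modular} if it arises as follows. Take a modular pair $(L,A_0)$, a finite index subgroup $A_1\le A_0$, a finitely generated free group $E$, and a finite index subgroup $\hat L\le L\times E$ invariant under $A_1\times\{\mathrm{id}\}$. The group $M$ is generated by a homomorphic image of $\hat L$ together with a further subgroup. Every element of $A_1$ induces an automorphism of $M$ fixing this subgroup pointwise, and $A$ consists of these automorphisms.
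\end{defn}

Centralizers of finite subgroups of $\Theta$ are finitely generated, so all the automorphism groups in this definition are finitely generated.

\section{Diagrams with constants}\label{s:constants}

A \emph{$V$--group} is a group equipped with a homomorphism from $V$, and \emph{$V$--homomorphisms} are those compatible with these maps. We need a diagram whose automorphisms fix the constants $V$. We deduce it from Theorem \ref{t:WR} by placing $V$ inside a rigid group.

\begin{lem}\label{l:retract}
Every finitely generated virtually free group $V$ is a retract of a hyperbolic group $\Theta$ which has an infinite normal subgroup with property (T).
\end{lem}

\begin{proof}
This is the Rips construction of Belegradek--Osin \cite{BO}. Let $\Theta_0$ be an infinite torsion-free hyperbolic group with property (T). Let $v$ and $x$ run over finite symmetric generating sets of $V$ and $\Theta_0$. By Osin's small cancellation theorem \cite[Theorem 2.4]{Osi10}, we can add to $V*\Theta_0$ relations $vxv^{-1}=w_{v,x}$, with $w_{v,x}\in\Theta_0$, so that the quotient $\Theta$ is hyperbolic and the image of $\Theta_0$ is infinite. This image is normal. The retraction $V*\Theta_0\to V$ kills the new relations, so it descends to $\Theta$.
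\end{proof}

\begin{prop}\label{p:constants}
Let $V$ be finitely generated and virtually free, and let $G'$ be a finitely generated $V$--group. The set of $V$--homomorphisms $G'\to V$ is the union of finitely many resolutions
\[
G'\to L_1\to\dots\to L_r\to V
\]
in which all maps and automorphisms are $V$--homomorphisms and each $(L_i,A_i)$ is modular.
\end{prop}

\begin{proof}
Take $\Theta$ from Lemma \ref{l:retract}. A $V$--homomorphism $G'\to V$ extends to a $\Theta$--homomorphism $G'*_V\Theta\to\Theta$. Conversely, any such map gives a $V$--homomorphism $G'\to V$ when composed with the retraction. So it suffices to prove the analogous statement for the set of retractions $L\to\Theta$, where $L$ is a finitely generated group containing $\Theta$.

This is an algebraic set over $\Theta$, and by Theorem \ref{t:WR}(1) we may use noetherian induction on it. After passing to a quotient, assume that each nontrivial element of $L$ survives under some retraction. Then the statement holds by induction for every proper quotient of $L$. If every retraction kills an element of some fixed finite subset of $L\setminus\{1\}$, we are done. Otherwise $L$ is a $\Theta$--limit group, and we decompose it as in Theorem \ref{t:WR}(2).

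In a splitting over virtually abelian subgroups, the normal property (T) subgroup of $\Theta$ fixes a unique vertex. Hence $\Theta$ fixes this vertex, and the vertex group is neither virtually abelian nor QH. It follows that $\Theta$ lies in a vertex group $U_0$ of our decomposition, and that $\Mod(U_0)$ acts on $\Theta$ by conjugations.

For each one-ended vertex group $U$, extend a finite generating set of $\Mod(U)$ to automorphisms of $L$ which are conjugations on the other vertex groups. Compose them with inner automorphisms so that they fix $\Theta$, and let $A_U$ be the group they generate. After precomposing with one element of each $A_U$, a retraction $\sigma$ satisfies one of the following.
\begin{enumerate}
\item[(a)] It kills an element of some $\Phi_U$.
\item[(b)] Its restriction to each vertex group lies in one of finitely many conjugacy classes.
\end{enumerate}
The retractions in (a) factor through finitely many proper quotients, and are covered by induction.

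In case (b) there are finitely many possibilities for $\sigma|_{U_0}$ itself, because $\sigma$ fixes $\Theta$ and $\Theta$ has finite center. So these retractions fall into finitely many families whose members agree on $U_0$ and are conjugate on the other vertex groups. Fix a member $\sigma_0$ of one family. Any other member is obtained from $\sigma_0$ by twisting along each edge $e$ by an element $z_e\in\Theta$ which centralizes the image $F_e$ of the edge group.

Twisting instead by formal letters $t_e$ defines a $\Theta$--homomorphism
\[
L\to L^+=\langle\Theta,t_e\mid[t_e,F_e]=1\rangle .
\]
Follow it by the automorphism $t_e\mapsto t_ez_e$, and then by the retraction killing all $t_e$. This recovers the given member of the family, and completes the resolution.
\end{proof}

\begin{rem}\label{r:finite}
Suppose that we are also given a homomorphism from $V$ to a finite group $Q$. Replace each $A_i$ by the finite index subgroup acting trivially on the finite set $\Hom(L_i,Q)$, and absorb coset representatives into the maps $\pi_i$. We get finitely many resolutions with the same union. In each of them, the composite of the fixed maps $L_i\to V\to Q$ is invariant under the new $A_i$. Thus all maps and automorphisms in the resolution commute with given homomorphisms to $Q$.
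\end{rem}

\section{Canonical paths}\label{s:paths}

Let $\Gamma$ act acylindrically on a $\delta$--hyperbolic space $X$, and fix $o\in X$. The diagonal action on $\Omega=\Gamma\times X$ is free. We measure distances in $\Omega$ using the second coordinate.

Let $\mc K$ be the complete graph whose vertices are the nonempty finite subsets of $\Omega$, and put $*=\{(1,o)\}$. The stabilizer of a vertex $u$ has order at most $|u|$.

\begin{prop}\label{p:paths}
For every $n$ there is a number $D$, depending only on $n,\delta,R_\e,N_\e$, with the following property. Let $(g_p)_{p\in P}$ be at most $n$ elements of $\Gamma$, and let $\mc T$ be a set of at most $n$ triples $(p,q,r)$ with $g_pg_q=g_r$. Then there are paths $\ell_p$ in $\mc K$ from $*$ to $g_p*$ such that:
\begin{enumerate}
\item Each vertex of $\ell_p$ has at most $D$ elements, has diameter at most $D$, and lies within $D$ of a geodesic $[o,g_po]$. The path has at most $D(1+d(o,g_po))$ edges.
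\item For $(p,q,r)\in\mc T$, cancelling backtracks turns the closed path $\ell_p\cdot g_p\ell_q\cdot\ell_r^{-1}$ into an initial segment of $\ell_p$, followed by a \emph{central loop}, followed by the reverse of that segment. The central loop has at most $D$ edges, and the union of its vertices has diameter at most $D$.
\item The edges of all the $\ell_p$ lie in at most $D$ orbits.
\end{enumerate}
\end{prop}

The idea is to mark one point near the center of each leg of each triangle, and to carry it along all pairs of sides which fellow travel near it. Acylindricity keeps the resulting marks from accumulating.

\subsection{Leaves}
Choose geodesics $I_p$ from $o$ to $g_po$. A \emph{side} is a pair $(\gamma,p)\in\Gamma\times P$. It is carried by the geodesic $\gamma I_p$, and we also denote it by $[a,b]$, where $a,b$ are its ends.

A \emph{triangle} consists of the sides $(\gamma,p)$, $(\gamma g_p,q)$ and $(\gamma,r)$, where $(p,q,r)\in\mc T$. It is \emph{basic} if $\gamma=1$. A triangle has three \emph{corners}, each formed by two sides $[a,b]$ and $[a,c]$ with \emph{apex} $a$. For any point $v$,
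\begin{equation}\label{e:corner}
(b|c)_v=(b|c)_a-d(a,v)+(a|b)_v+(a|c)_v .
\end{equation}

Let $R$ be a large number, chosen in the next lemma. The corner is \emph{open at $v$} if $(b|c)_v\ge R$. By \eqref{e:corner}, this holds whenever $d(a,v)\le(b|c)_a-R$.

Let $v$ be a point on a side $s_0$, at distance at least $R$ from both its ends. The \emph{leaf} of $(v,s_0)$ is the set of sides which can be reached from $s_0$ by crossing corners open at $v$.

\begin{lem}\label{l:leaf}
There are $R>3\delta$ and $N_1$, depending only on $n,\delta,R_\e,N_\e$, such that the leaf of any such $(v,s_0)$ has the following properties.
\begin{enumerate}
\item Every side $[a,b]$ in it satisfies $(a|b)_v\le2\delta$.
\item For each $p$ and $t$, it contains at most $N_1$ sides $(\gamma,p)$ with $t\le d(\gamma o,v)\le t+1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x^\pm$ be the ends of $s_0$. Call a side \emph{aligned} if its ends can be labelled $y^\pm$ so that $(x^\pm|y^\pm)_v\ge R_1$. Here $R_1>3\delta$ is chosen below, independently of $n$, and we will take $R\ge R_1$. Since $(x^+|x^-)_v=0$, an aligned side satisfies (1). It also stays $O(\delta)$--close to $s_0$ for a distance $R_1-O(\delta)$ in both directions from $v$.

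We first prove the bound in (2) for the set of all aligned sides. Suppose that $(\gamma,p)$ is aligned and $t\le d(\gamma o,v)\le t+1$. Let $z,z'\in I_p$ be at distances $t$ and $t+\lambda$ from $o$, where $\lambda\le R_1-O(\delta)$. There is $\e=O(\delta)$ such that $\gamma z$ is within $\e/2$ of $v$, and $\gamma z'$ is within $\e/2$ of one of the two points of $s_0$ at distance $\lambda$ from $v$. Take $\lambda=R_\e$, and choose $R_1$ large enough to allow this. Acylindricity leaves at most $N_1=2N_\e$ possibilities for $\gamma$.

It remains to show that every side $s$ in the leaf is aligned. Choose a shortest sequence $s_0,\dots,s_m=s$ of sides joined by open corners. Its terms are distinct, and by induction on $m$ we may assume that $s_0,\dots,s_{m-1}$ are aligned.

Write $s_{j-1}=[a,b]$ and $s_j=[a,c]$, and put $r_j=(b|c)_v\ge R$. Since $(a|b)_v\le2\delta$, hyperbolicity gives $(a|c)_v\le3\delta$. So \eqref{e:corner} gives
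\[
r_j=(b|c)_a-d(a,v)+O(\delta).
\]
There are at most $6n$ orbits of corners with a distinguished side. If this orbit is given, and $r_j$ is given up to an error of $1$, then the distance from $v$ to each end of $s_{j-1}$ is determined up to $O(\delta)$. By the previous paragraph, each unit interval therefore contains at most $N_2$ of the numbers $r_j$, where $N_2=O(\delta)\,nN_1$. Hence
\[
4\sum_je^{-\eta r_j}\le\frac{4N_2\,e^{-\eta R}}{1-e^{-\eta}} .
\]
Choose $R\geq R_1$ so that the right side is at most $e^{-\eta R_1}$.

Transport the labels $\pm$ along the sequence. At each step one end is unchanged, and the other moves from $b$ to $c$. If the end labelled $+$ moves at some step, then \eqref{e:chain} gives $(x^+|y^+)_v\ge R_1$. If it never moves, this product is $d(v,x^+)\ge R$. The same holds for the other end, so $s$ is aligned.
\end{proof}

\subsection{Marks and slices}
In the rest of this section, \emph{bounded} means bounded in terms of $n,\delta,R_\e,N_\e$. By Lemma \ref{l:leaf}(1), the point $v$ is within $c_0=O(\delta)$ of every side in its leaf. Put $\Delta=10c_0$.

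Call a corner \emph{long} if $(b|c)_a\ge2R+2\Delta$. For each long corner of a basic triangle, choose the point $v$ on one of its sides $s_0$ with
\[
d(a,v)=(b|c)_a-R-2\Delta .
\]
For every $\gamma\in\Gamma$, place the \emph{mark} $\gamma(1,v)\in\Omega$ on each side in the $\gamma$--translate of the leaf of $(v,s_0)$. Let $Z(s)$ be the set of marks on the side $s$.

The sets $Z(s)$ depend equivariantly on $s$. By Lemma \ref{l:leaf}(2), at most $3nN_1$ marks on $(\gamma,p)$ have distance from $\gamma o$ in a given unit interval. By the definition of a leaf:
\begin{equation}\label{e:agree}
\text{the two sides of a corner have the same marks }\omega\text{ with }d(a,\omega)\le(b|c)_a-R .
\end{equation}

We order the marks as in \cite{RS}. For marks on $s=[a,b]$, write $\omega\prec\omega'$ if $d(\omega,\omega')>\Delta$ and $d(a,\omega)<d(a,\omega')$. All marks are within $c_0$ of the geodesic, so $\prec$ is transitive, and it is reversed when $a$ and $b$ are exchanged. Define the \emph{height}
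\[
h(\omega)=\#\{\omega'\mid\omega'\prec\omega\}-\#\{\omega'\mid\omega\prec\omega'\}.
\]
The \emph{slices} of $s$ are the nonempty level sets of $h$. If $\omega\prec\omega'$ then $h(\omega)<h(\omega')$. So slices have diameter at most $\Delta$ and bounded cardinality.

The path of the side $(\gamma,p)$ starts at $\gamma*$, visits the slices in order of height, and ends at $\gamma g_p*$. Reading the side backwards reverses this path. Let $\ell_p$ be the path of $(1,p)$.

\begin{proof}[Proof of Proposition \ref{p:paths}]
Part (1) follows from the construction.

For (2), consider a long corner with apex $a$. Put $t=(b|c)_a-R$, and let $\omega_0$ be the mark chosen for this corner, so that $d(a,\omega_0)=t-2\Delta$. On either side $s$ of the corner, oriented away from $a$, we have
\[
h(\omega)+|Z(s)|=2\,\#\{\omega'\mid\omega'\prec\omega\}+\#\{\omega'\mid d(\omega,\omega')\le\Delta\}.
\]
By \eqref{e:agree}, this number is the same on the two sides whenever $d(a,\omega)\le t-\Delta$. Every mark of height at most $h(\omega_0)$ satisfies this inequality. So the two paths coincide from the apex up to and including the slice containing $\omega_0$. Call this common segment the \emph{leg} of the corner. For a corner which is not long, the leg is just the vertex at the apex.

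The marks in a leg satisfy $d(a,\omega)<(b|c)_a$. Since $(b|c)_a+(a|c)_b=d(a,b)$, the two legs on the side $[a,b]$ share no slice. The \emph{central part} of the side runs from the last vertex of one leg to the last vertex of the other. Its marks satisfy
\[
d(a,\omega)\ge(b|c)_a-2R-3\Delta,\qquad d(b,\omega)\ge(a|c)_b-2R-3\Delta .
\]
They therefore lie at bounded distance from the center of the triangle, as does the apex of any corner which is not long. In particular they are bounded in number. The three central parts form the central loop, which proves (2).

For (3), there are at most $n$ orbits of edges having no slice as an endpoint. Let $e$ be an edge in the path of a side, with a slice $u$ as an endpoint, and choose a mark $\omega\in u$. There is a sequence of corners open at $\omega$ which leads to the side on which $\omega$ was originally chosen, up to translation. We follow this sequence.

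Suppose that $e$ lies in the path of the current side $[a,b]$, and that the next corner has apex $a$ and third vertex $c$. If $u$ is in the central part for this triangle, we stop. Otherwise $u$ lies in one of the two legs and is not its last vertex. It cannot lie in the leg at $b$. Indeed both corners would then be open at $\omega$, so that $(a|b)_\omega\ge R-\delta>2\delta$, contrary to Lemma \ref{l:leaf}(1). Thus $e$ lies in the leg at $a$, and hence in the path of the next side.

On the original side, the slice containing $\omega$ is the last vertex of a leg. So we always reach a triangle in which $e$ is an edge of a side and has an endpoint in the central part of that side. By (2), there are boundedly many orbits of such edges.
\end{proof}

\section{Reduction to non-divergent homomorphisms}\label{s:family}

\begin{proof}[Proof of Theorem \ref{t:family}]
Choose a presentation of $G$ with a finite generating set $P$ and a finite set $\mc T$ of relations of the form $pq=r$. Let $\rho\colon G\to\Gamma$ with $\Gamma\in\mc G$, and apply Proposition \ref{p:paths} to $g_p=\rho(p)$. All bounds below are independent of $\rho$ and $\Gamma$.

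Take the component containing $*$ of the union of the translates of the $\ell_p$. Let $V$ be the group of paths for the action of its stabilizer. By parts (1) and (3) of the proposition, $V$ is the fundamental group of a graph of groups $\mathbb V$ with boundedly many edges and with vertex groups of bounded order. The map $\ev$ is injective on these vertex groups.

Let $\mathbb V_c$ be the subgraph formed by the images of the central loops and all the vertices. Collapsing its components gives a splitting of $V$ over finite groups, with vertex groups $V_1,\dots,V_m$. For $\tau\in\mc T$, the central loop of $\tau$ determines a conjugacy class in $\ker\ev$. It has a representative $c_\tau$ in some $V_i$, given by a closed path of bounded length in $\mathbb V_c$. There are finitely many possibilities for $(\mathbb V,\mathbb V_c,(c_\tau))$, and we treat each one that occurs separately.

Put $\Lambda=V/\langle\!\langle c_\tau\rangle\!\rangle$. The map $\ev$ induces $\psi\colon\Lambda\to\Gamma$, and the finite edge groups inject under $\psi$. So $\Lambda$ inherits a splitting over finite groups whose vertex groups are quotients of the $V_i$.

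Each $V_i$ is either finite, or generated by closed paths of bounded length in $\mathbb V_c$. The endpoints of an edge of a central loop are at bounded distance in the space on which $\Gamma$ acts. In either case $\|\ev|_{V_i}\|$ is bounded.

Consider the $V$--group
\[
G'=\bigl\langle V,\ x_p\ (p\in P),\ w_\tau\ (\tau\in\mc T)\ \bigm|\ x_px_qx_r^{-1}=w_\tau c_\tau w_\tau^{-1}\text{ for }\tau=(p,q,r)\bigr\rangle .
\]
The assignment $p\mapsto x_p$ defines a homomorphism $G\to G'/\langle\!\langle c_\tau\rangle\!\rangle$. By Proposition \ref{p:paths}(2), there is a $V$--homomorphism $\sigma\colon G'\to V$ with $\sigma(x_p)=(\rho(p),\ell_p)$. It induces $\phi\colon G\to\Lambda$ with $\rho=\psi\circ\phi$.

Now apply Proposition \ref{p:constants} to $G'$. All maps and automorphisms in the resulting resolutions fix the $c_\tau$, so they descend to the quotients $M_i=L_i/\langle\!\langle c_\tau\rangle\!\rangle$. This gives finitely many resolutions from $G$ to $\Lambda$, with virtually modular groups, and one of them contains $\phi$.
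\end{proof}

\section{Mapping class groups}\label{s:MCG}

Put $\Gamma=\MCG(\Sigma)$ and fix a finite symmetric generating set. Glue a one-holed torus to each boundary component of $\Sigma$ to obtain a surface $S$. Then $\Gamma$ embeds in $\MCG(S)$ \cite[Theorem 3.18]{FM}. We use \cite{FM} for standard facts on mapping class groups, and \cite{MM1,MM2} for curve graphs and subsurface projections, which are taken in $S$.

\subsection{Domains}
A \emph{domain} is an isotopy class of connected essential subsurfaces $Y\subset\Sigma$ such that either $\xi(Y)\ge1$ or $Y$ is an annulus. Annuli may be parallel to $\partial\Sigma$, and are given complexity $0$. Let $\Gamma_Y\le\Gamma$ be the subgroup supported in $Y$.

Two domains are \emph{disjoint} if they are distinct and have disjoint representatives. In that case their groups commute, and each group fixes the other domain. If two distinct domains in one orbit are not disjoint, then the boundary of each has nonempty projection to the other.

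Let $Y_1,\dots,Y_s=\Sigma$ represent the $\Gamma$--orbits of domains, listed in order of nondecreasing complexity. An element of $\Gamma$ is \emph{$(j,\ell)$--simple} if it is a product of at most $\ell$ factors, each of which is a generator or lies in one of $\Gamma_{Y_1},\dots,\Gamma_{Y_j}$. A homomorphism from a group with a fixed finite generating set is $(j,\ell)$--simple if the images of the generators are. Every homomorphism to $\Gamma$ is $(s,1)$--simple, while only finitely many homomorphisms from a given group are $(0,\ell)$--simple. Theorem \ref{t:MCG} will follow from the next result by induction.

\begin{prop}\label{p:step}
Let $G$ be finitely presented, and let $j,\ell\ge1$. There are $\ell'$ and finitely many resolutions, with virtually modular $A_i$, from $G$ to finitely presented groups $M$, with the following property. Every $(j,\ell)$--simple homomorphism $G\to\Gamma$ equals $\psi\circ\phi$, where $\phi$ lies in one of the resolutions and $\psi\colon M\to\Gamma$ is $(j-1,\ell')$--simple.
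\end{prop}

Until this proposition is proved, fix $j$, and put $Y=Y_j$ and $H=\mathrm{Stab}_\Gamma(Y)$. The group $\Gamma_Y$ is normal in $H$. We call an element \emph{$\ell$--low} if it is $(j-1,\ell)$--simple, and \emph{low} if it is $\ell$--low for a bounded $\ell$. Bounds may depend on $\Sigma$ and on the data fixed in each statement, but not on the elements or homomorphisms under consideration.

Fix a finite filling set of curves $\mu$ in $S$, and a vertex $o$ in its projection to the curve graph $\mc C(Y)$. For $h\in H$ put $|h|=d_{\mc C(Y)}(o,ho)$. Let $d_W$ denote the diameter of the union of the projections to $W$. There is a constant $C$ such that, for all $W\in\Gamma Y$:
\begin{enumerate}
\item[(P1)] $d_W(\mu,\mu)\le C$, and $d_W(\mu,\partial Y)\le C$ if $\partial Y$ projects to $W$;
\item[(P2)] $d_W(\mu,a\mu)\le C\ell$ if $a$ is $\ell$--low;
\item[(P3)] $d_W(\mu,y\mu)\le C$ if $y\in\Gamma_Y$ and $W\ne Y$;
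\item[(P4)] $d_Y(\mu,h\mu)$ and $|h|$ differ by at most $C$ for $h\in H$.
\end{enumerate}
These are standard. Projection distances are bounded in terms of intersection numbers, which gives (P1) and the case of generators in (P2). Part (P4) follows from (P1). Now let $y\in\Gamma_{Y_i}$ with $i\le j$ and $W\ne Y_i$. Since $\xi(W)\ge\xi(Y_i)$, either $W$ is disjoint from $Y_i$, or a component of $\partial Y_i$ projects to $W$. In the first case $y$ moves the points of $\mc C(W)$ a uniformly bounded distance. In the second, $y$ fixes that component, which has bounded intersection with $\mu$. This gives (P3), and (P2) follows by the triangle inequality.

\begin{lem}\label{l:low}
Suppose that $h\in H$ is the product of an element of $\Gamma_Y$ and a low element of $H$. If $|h|$ is bounded, then $h$ is low.
\end{lem}

\begin{proof}
By (P2) and (P4) we may assume that $h\in\Gamma_Y$. If $Y$ is an annulus, then $h$ is a bounded power of a Dehn twist.

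Otherwise $\Gamma_Y$ acts on the connected graph $\mc C(Y)$ with finitely many orbits of edges. So $h$ is a product of boundedly many elements, taken from a fixed finite set and from the stabilizers of finitely many fixed curves. The stabilizer of a curve in $\Gamma_Y$ has a finite index subgroup which is a product of finitely many commuting groups $\Gamma_W$ with $\xi(W)<\xi(Y)$. Each of these is conjugate to some $\Gamma_{Y_i}$ with $i<j$.
\end{proof}

\subsection{Relations}
We show next that every relation between low elements and elements of $\Gamma_Y$ follows from relations of three simple kinds. The first lemma is a form of the ping-pong argument for right-angled Artin subgroups; compare \cite{CLM}.

Consider a word $a_0y_1a_1\cdots y_ra_r$ in which the $a_i$ are $\ell$--low and $y_i\in\Gamma_Y$. Put
\[
b_i=a_0\cdots a_{i-1},\qquad W_i=b_iY,\qquad z_i=b_iy_ib_i^{-1}\in\Gamma_{W_i}.
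\]
The word is then equal to $z_1\cdots z_rb_{r+1}$. Call it \emph{reducible} if there are $i<k$ such that $W_i=W_k$ and $W_m$ is disjoint from $W_i$ for all $i<m<k$.

\begin{lem}\label{l:nontrivial}
For $r,\ell\ge1$ there is $\lambda$ such that, if the word is not reducible and $|y_i|>\lambda$ for all $i$, then it is nontrivial in $\Gamma$.
\end{lem}

\begin{proof}
Put $u_i=a_0y_1\cdots y_{i-1}a_{i-1}=z_1\cdots z_{i-1}b_i$ and $U_i=u_iY$. Consider the images of $\mu$ under the successive prefixes of the word, and let $W\in\Gamma Y$. Consecutive images are at $d_W$--distance at most $C\ell$, except at the steps from $u_i\mu$ to $u_iy_i\mu$ with $U_i=W$. At such an \emph{exceptional} step the distance is more than $\lambda-C$.

For large $\lambda$, any stretch of this sequence with exactly one exceptional step for $W$ has ends at $d_W$--distance more than $2C$. So it suffices to show that the $U_i$ are distinct.

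Suppose that $U_i=U_k$, with $k-i>0$ minimal. Let $m$ be the least index with $i<m<k$ for which $W_m$ is not disjoint from $W_i$, and put $m=k$ if there is none. Then $z_i,\dots,z_{m-1}$ all fix $W_i$, so
\[
(U_i,U_m)=z_1\cdots z_{m-1}(W_i,W_m).
\]
Since the word is not reducible, $W_m\ne W_i$. Hence $m<k$, and $\partial U_i=\partial U_k$ projects to $U_m$. By (P1), both $u_i\mu$ and $u_k\mu$ are within $C$ of this projection. But by minimality there is exactly one exceptional step for $U_m$ between them. This is a contradiction.
\end{proof}

For finite sets $B\subset\Gamma$ and $P\subset H$, let $G(B,P)$ be the group with generators $[g]$, for $g\in B\cup P$, and with the following relations:
\begin{enumerate}
\item[(R1)] $[g][h]=[gh]$ whenever $g,h,gh\in B$;
\item[(R2)] $[g][h]=[gh]$ whenever $g,h,gh\in P$;
\item[(R3)] $[y]$ commutes with $[d][y'][d]^{-1}$ whenever $y,y'\in P\cap\Gamma_Y$, $d\in B$, and $dY$ is disjoint from $Y$.
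\end{enumerate}
The assignment $[g]\mapsto g$ defines a homomorphism $G(B,P)\to\Gamma$.

Call $(B,P)$ \emph{$n$--bounded} if both sets have at most $n$ elements, the elements of $B$ are $n$--low, and each element of $P$ is the product of an element of $\Gamma_Y$ and an $n$--low element of $H$.

\begin{lem}\label{l:relations}
For all $r$ and $\ell$ there is $n$ with the following property. Suppose that $a_0y_1\cdots y_ra_r=1$, where the $a_i$ are $\ell$--low and $y_i\in\Gamma_Y$. Then $[a_0][y_1]\cdots[y_r][a_r]=1$ in $G(B,P)$ for some $n$--bounded pair with $a_i\in B$ and $y_i\in P$.
\end{lem}

\begin{proof}
We use induction on $r$, for all $\ell$ at once. For $r=0$ take $B=\{1\}$. Let $r\ge1$. Put all products of consecutive $a_i$ in $B$, and put the $y_i$ in $P$. By Lemma \ref{l:nontrivial} there are two cases.

Suppose first that $|y_i|\le\lambda$ for some $i$. Then $y_i$ is low by Lemma \ref{l:low}. Add $y_i$, $a_{i-1}y_i$ and $a_{i-1}y_ia_i$ to $B$. By (R1), the word becomes one with $r-1$ letters from $\Gamma_Y$.

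Suppose instead that the word is reducible, with indices $i<k$. By (R3), the formal conjugate $z_k$ commutes with $z_m$ in $G(B,P)$ for $i<m<k$. So it can be moved next to $z_i$. The element $h=a_i\cdots a_{k-1}$ lies in $H$, and
\[
z_iz_k=b_i\,y\,b_i^{-1},\qquad\text{where }y=y_ihy_kh^{-1}\in\Gamma_Y .
\]
Add $h$, $hy_k$, $hy_kh^{-1}$ and $y$ to $P$, so that this identity follows from (R1) and (R2). The word now equals the one in which $y_i$ is replaced by $y$, the letter $y_k$ is deleted, and $a_{k-1}a_k$ is a single letter.

In both cases, apply the inductive hypothesis to the shorter word and take the union of the sets obtained.
\end{proof}

\subsection{Finite subgroups}
In this subsection $\xi(Y)\ge1$. Let $Y^\circ$ be the interior of $Y$, regarded as a punctured surface. Restriction defines a homomorphism $H\to\MCG(Y^\circ)$. Its image $\bar H$ has finite index. Its kernel $K$ centralizes $\Gamma_Y$, and $K\cap\Gamma_Y$ is the free abelian group generated by the twists about $\partial Y$.

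The group $\bar H$ is virtually torsion-free and has finitely many conjugacy classes of finite subgroups. It acts acylindrically on the hyperbolic graph $\mc C(Y)$. This is \cite{Bow08} for $\xi(Y)\ge2$, and follows from \cite[Proposition 5.2]{Osi16} for the Farey graph.

The next lemma is close to a result of Tang \cite{Tan} on unbranched regular covers, and the proof uses the same idea.

\begin{lem}\label{l:fixed}
Let $F\le\bar H$ be finite, with centralizer $C(F)$. Then $C(F)$ is finitely generated. For every $r$, the vertices of $\mc C(Y)$ whose $F$--orbit has diameter at most $r$ lie in a bounded neighborhood of a $C(F)$--orbit.
\end{lem}

\begin{proof}
Suppose that $\xi(Y)=1$. Then $\bar H$ is virtually free, so $C(F)$ is finitely generated. The group $\bar H$ acts on the Farey graph through $\mathrm{PSL}_2(\mathbb Z)$, with finite kernel. If $F$ lies in the kernel, then $C(F)$ has finite index and acts coboundedly. Otherwise $F$ contains a rotation about the center of an edge or a triangle of the Farey tessellation. Any path from a vertex to its image meets that cell, so the set in question is bounded.

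Now suppose that $\xi(Y)\ge2$. Realize $F$ by isometries of a finite area hyperbolic metric $m_0$ on $Y^\circ$ \cite{Ker}. Let $O$ be the quotient orbifold with its cone points removed. A finite index subgroup of $\MCG(O)$ lifts to mapping classes in $C(F)$, and these lifts generate a finite index subgroup of $C(F)$ \cite{MH}. In particular $C(F)$ is finitely generated.

Let $A$ be an $F$--orbit of curves of diameter at most $r$. Realize its elements by geodesics, and let $I$ be the largest intersection number between two of them. For $a\in A$ let $\theta_a$ be a closed $1$--form supported in a thin collar of $a$, with integral $1$ across the collar. Using the distance to $a$, choose these forms to be equivariant up to sign. For $t>0$ the metric
\[
m=t\,m_0+\sum_{a\in A}\theta_a^2
\]
is $F$--invariant. Every representative of a curve $\gamma$ has $m$--length at least $i(\gamma,a)$ for each $a\in A$. As $t\to0$, the area of $m$ tends to a limit which is at most
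\[
\sum_{\{a,b\}\subset A}\int|\theta_a\wedge\theta_b|=\sum_{\{a,b\}\subset A}i(a,b).
\]
So for small $t$ the area is at most $|F|^2(I+1)$.

If $O$ is not a thrice-punctured sphere, then it contains an essential simple closed curve of bounded extremal length in the conformal structure of $m$. This follows from Bers' theorem and \cite{Mas}. Let $\gamma$ be a component of its preimage, which is an essential curve in $Y^\circ$. Such curves $\gamma$ lie in finitely many $C(F)$--orbits. If $O$ is a thrice-punctured sphere, then $m$ defines the unique point of Teichm\"uller space fixed by $F$, and we let $\gamma$ be a curve chosen once and for all.

In both cases the definition of extremal length gives $i(\gamma,a)^2\le C'(I+1)$ for all $a\in A$, with $C'$ independent of $A$. If $I=0$, then $\gamma$ is at bounded distance from $A$. Otherwise choose $a,b\in A$ with $i(a,b)=I$, so that
\[
i(a,\gamma)\,i(\gamma,b)\le2C'\,i(a,b).
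\]
By Bowditch's description of geodesics \cite[Sections 4 and 6]{Bow06}, such an inequality puts $\gamma$ at bounded distance from any geodesic $[a,b]$. Since $d(a,b)\le r$, the lemma follows.
\end{proof}

We now fix a graph $\mc S$ on which $\bar H$ acts. Let $F_0=1,F_1,\dots,F_m$ represent the conjugacy classes of finite subgroups. The vertex set of $\mc S$ is $\bigsqcup_i\bar H/F_i$, and the base vertex $*$ is the coset $F_0$. We locate the vertex $hF_i$ at the set $hF_io\subset\mc C(Y)$.

The vertices fixed by a finite subgroup $F$ form finitely many $C(F)$--orbits, and $C(F)$ is finitely generated. We may therefore add finitely many orbits of edges so that, for every finite $F$, the $F$--fixed vertices span a nonempty connected subgraph. By Lemma \ref{l:fixed}, a point of $\mc C(Y)$ with bounded $F$--orbit is at bounded distance from an $F$--fixed vertex of $\mc S$.

\subsection{Lifting}
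Given groups $V$ and $E$ with homomorphisms onto a finite group $Q$, write $\hat V=V\times_QE$ for the fiber product. Let $N_V$ be the kernel of $\hat V\to E$. We identify it with a finite index subgroup of $V$. A \emph{triangle} in $P$ is a triple $\tau=(g,h,gh)$ of elements of $P$. The domain $Y$ is again arbitrary.

\begin{prop}\label{p:lift}
Let $(B,P)$ be $n$--bounded. There are a finitely generated virtually free group $V$, a finitely generated free group $E$, a fiber product $\hat V=V\times_QE$ with a finite generating set, and a homomorphism $\ev\colon\hat V\to H$. There are also elements $\hat g\in\hat V$ for $g\in P$, and $w_\tau,c_\tau,\kappa_\tau\in\hat V$ for each triangle $\tau$. These satisfy the following, with all bounds depending only on $n$.
\begin{enumerate}
\item $\ev(N_V)\le\Gamma_Y$, and the generators of $\hat V$ evaluate to low elements.
\item $\ev(\hat g)=g$ and $\ev(c_\tau)=\ev(\kappa_\tau)=1$. The $V$--coordinate of $\kappa_\tau$ is trivial, and for $\tau=(g,h,gh)$,
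\[
\hat g\,\hat h\,\widehat{gh}^{\,-1}=w_\tau c_\tau w_\tau^{-1}\kappa_\tau .
\]
\item Up to isomorphism there are finitely many possibilities for the \emph{pattern}. This consists of the diagram $V\to Q\leftarrow E$, the generating set, the elements $c_\tau$ and $\kappa_\tau$, the elements $\hat g$ for $g\in B\cap P$, and the $E$--coordinates of all the $\hat g$ and $w_\tau$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose first that $Y$ is an annulus. Its Dehn twist $T$ is central in $H$. It acts coboundedly on $\mc C(Y)$, and $|T^k|$ differs from the absolute value of $k$ by a bounded amount. Write each $g\in P$ as $T^{k_g}s_g$ with $|s_g|$ bounded, taking $k_g=0$ if $g\in B$. The $s_g$ are low by Lemma \ref{l:low}.

Let $V=\langle T\rangle$ and $Q=1$, and let $E$ be free on the symbols $s_g$. Put $\hat g=(T^{k_g},s_g)$, $w_\tau=\kappa_\tau=1$ and $c_\tau=\hat g\hat h\widehat{gh}^{\,-1}$. The exponent $k_g+k_h-k_{gh}$ is bounded, because the corresponding power of $T$ is the inverse of $s_gs_hs_{gh}^{-1}$. This proves the proposition in this case.

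From now on $\xi(Y)\ge1$.

\smallskip
\emph{Step 1: the group $V$.} Apply Proposition \ref{p:paths} to the action of $\bar H$ on $\mc C(Y)$, the images of the elements of $P$, and all triangles. Call an edge \emph{special} if it is a translate of an edge in a central loop, or of an edge in the path of an element of $B\cap P$. There are boundedly many orbits of special edges, and the endpoints of each are at bounded distance in $\mc C(Y)$.

Map the vertices of the translates of the canonical paths equivariantly to $\mc S$. We send $*$ to $*$, and send each slice to a vertex at bounded distance which is fixed by its stabilizer. Enlarge $\mc S$ to a graph $\mc Z$ by joining the images of the endpoints of each special edge, when these images are distinct.

Now extend the map equivariantly over edges. A special edge goes to an edge or a vertex of $\mc Z$. For any other edge, send its midpoint to a vertex of $\mc S$ fixed by the stabilizer of the edge. Then send each half-edge to a path in $\mc S$ fixed by the stabilizer of that half-edge. Such paths exist by the choice of $\mc S$.

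Let $\hat H$ be the group of paths for the action of $H$ on $\mc Z$. The elements of $K$, paired with the trivial path, form a normal subgroup. Put $V=\hat H/K$, which is the group of paths for $\bar H$. The graph $\mc Z$ has boundedly many orbits of edges, and stabilizers of bounded order in $\bar H$. So $V$ is virtually free and lies in a finite list, and it has boundedly many elements of any bounded length. Each edge of $\mc Z$ joins vertices at bounded distance in $\mc C(Y)$. Hence $|\ev(x)|$ is bounded whenever $x\in\hat H$ has bounded length.

The image of the canonical path of $g$ defines $\hat g\in\hat H$, which has bounded length if $g\in B$. For a triangle $\tau$, the element $\hat g\hat h\widehat{gh}^{\,-1}$ is represented by a path followed by a loop of bounded length and the reverse path. As $\mc Z/\bar H$ has bounded diameter, this element equals $w_\tau c_\tau w_\tau^{-1}$, where $w_\tau\in\hat H$, and $c_\tau$ has bounded length and $\ev(c_\tau)=1$.

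\smallskip
\emph{Step 2: boundary twists.} Fix a characteristic subgroup $N\le\Gamma_Y$ of finite index whose image $\bar N\le\bar H$ is torsion-free. Put $Z=N\cap K$ and $\hat N=\ev^{-1}(N)$. The group $K$ centralizes $\hat N$, so $Z$ is central in $\hat N$. Since $\bar N$ acts freely and without inversions on $\mc Z$, the group $\hat N/Z=\pi_1(\mc Z/\bar N)$ is free. So there is a retraction $\pi\colon\hat N\to Z$.

The conjugation action of $\hat H$ on $\Hom(\hat N,Z)$ factors through $\hat H/\hat NK=H/NK$, a finite group whose order $m$ depends only on $Y$. The sum of the translates of $\pi$ under this group is an equivariant homomorphism $\hat N\to Z$. It restricts to multiplication by $m$ on $Z$. Let $N_0$ be its kernel.

Then $N_0$ is normal in $\hat H$, and $N_0\cap K=1$ because $Z$ is torsion-free. Moreover $\hat N/N_0Z$ embeds in $Z/mZ$. So $N_0$ maps isomorphically to a normal subgroup $N_V$ of bounded index in $V$. With $Q=V/N_V$ we have
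\[
\hat H=V\times_Q(\hat H/N_0).
\]

\smallskip
\emph{Step 3: the group $E$.} We may multiply any $w_\tau$ by an element of $K$, since $K$ centralizes $c_\tau\in\hat N$. So assume that $\ev(w_\tau)$ lies in $\Gamma_Y$ times a fixed finite transversal of $\Gamma_YK$ in $H$. Choose a lift to $\hat H$ of each element of $Q$ with the same property.

For each of these lifts, and for each $\hat g$, $w_\tau$ and $c_\tau$, choose an element of bounded length in its $N_0$--coset. For $c_\tau$, and for $\hat g$ with $g\in B$, choose the element itself. All the chosen elements evaluate to low elements by Lemma \ref{l:low}. Let $E$ be the free group on them, and define $\ev$ on $\hat V$ as the composite
\[
V\times_QE\to V\times_Q(\hat H/N_0)=\hat H\to H .
\]

The group $\hat V$ is generated by $N_V$ and the pairs $(\bar\beta,\beta)$, where $\beta$ is a basis element of $E$ and $\bar\beta$ is its image in $V$. The group $N_V$ has a generating set of bounded length. These generators evaluate into $\Gamma_Y$, and so to low elements. This gives (1).

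Lift $\hat g$, $w_\tau$ and $c_\tau$ to $\hat V$ by taking the chosen coset representative as the $E$--coordinate. Define $\kappa_\tau$ by the equation in (2). Its $V$--coordinate and its evaluation are trivial by Step 1, and its $E$--coordinate has length at most $6$. This gives (2) and (3).
\end{proof}

\subsection{The diagram}

\begin{proof}[Proof of Proposition \ref{p:step}]
Let $\rho\colon G\to\Gamma$ be $(j,\ell)$--simple. Write the image of each generator as a word of bounded length in low elements and elements of $\Gamma_Y$. Put these letters in $B$ and $P$ respectively, together with their inverses and $1$. Add to $B$ the products needed to merge adjacent low letters in the relators of $G$, and apply Lemma \ref{l:relations} to each relator. We obtain a factorization of $\rho$ as
\[
G\to G(B,P)\to\Gamma ,
\]
where $(B,P)$ is $n$--bounded and $n$ depends only on $G$ and $\ell$.

Now apply Proposition \ref{p:lift}. There are finitely many possibilities for the presentation (R1)--(R3) of $G(B,P)$, the map from $G$, and the pattern. We treat each separately. Write $\bar x$ and $e(x)$ for the $V$-- and $E$--coordinates of $x\in\hat V$.

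Let $L$ be a finitely generated $V$--group with a homomorphism $L\to Q$ extending $V\to Q$. Put $\hat L=L\times_QE$, which is a $\hat V$--group. Let $J_L\le\hat L$ be the preimage of the subgroup of $E$ generated by the $e(\hat y)$, for $y\in P\cap\Gamma_Y$. Define $M(L)$ to be the group generated by $\hat L$ and the symbols $[b]$, for $b\in B$, subject to (R1) and the relations
\begin{enumerate}
\item[(M1)] $[b]=\hat b$ for $b\in B\cap P$;
\item[(M2)] $c_\tau=\kappa_\tau=1$ for each triangle $\tau$;
\item[(M3)] $J_L$ commutes with $[d]J_L[d]^{-1}$ whenever $d\in B$ and $dY$ is disjoint from $Y$.
\end{enumerate}
A $V$--homomorphism $L\to L'$ commuting with the maps to $Q$ induces a homomorphism $M(L)\to M(L')$ which fixes each $[b]$.

Put $M=M(V)$. The group $\hat V$ is finitely presented, and $J_V$ is generated by $N_V$ and the finitely many $\hat y$. So $M$ is finitely presented. Also $\ev(J_V)\le\Gamma_Y$, so (M3) holds in $\Gamma$. Hence $\ev$ and $[b]\mapsto b$ define a homomorphism $\psi\colon M\to\Gamma$. It is $(j-1,\ell')$--simple for some bounded $\ell'$, by Proposition \ref{p:lift}(1).

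Next let $G'$ be the $V$--group generated by $V$ and letters $x_g$, for $g\in P$, and $v_\tau$, for each triangle $\tau=(g,h,gh)$, subject to the relations
\[
x_b=\overline{\hat b}\quad(b\in B\cap P),\qquad\qquad x_gx_hx_{gh}^{-1}=v_\tau\bar c_\tau v_\tau^{-1}.
\]
The $V$--coordinates of the $\hat g$ and $w_\tau$ define a $V$--homomorphism $\sigma\colon G'\to V$. The composite $G'\to V\to Q$ is determined by the $E$--coordinates of these elements, and so depends only on the pattern. We use it to form $M(G')$.

We claim that
\[
[b]\mapsto[b]\quad(b\in B),\qquad\qquad[g]\mapsto(x_g,e(\hat g))\quad(g\in P)
\]
defines a homomorphism $G(B,P)\to M(G')$. The two formulas agree on $B\cap P$ by (M1). The relations (R1) hold by definition, and (R3) follows from (M3). For (R2), put $w=(v_\tau,e(w_\tau))$. Comparing coordinates shows that, in $G'\times_QE$,
\[
(x_g,e(\hat g))\,(x_h,e(\hat h))\,(x_{gh},e(\widehat{gh}))^{-1}=wc_\tau w^{-1}\kappa_\tau .
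\]
This is trivial in $M(G')$ by (M2), which proves the claim. The homomorphism $\rho$ is the composite
\[
G\to G(B,P)\to M(G')\xrightarrow{\ \sigma\ }M(V)\xrightarrow{\ \psi\ }\Gamma ,
\]
and the first two maps belong to a finite list.

Finally, apply Proposition \ref{p:constants} and Remark \ref{r:finite} to $G'$. Keep the resolutions $G'\to L_1\to\dots\to L_r\to V$ which induce the prescribed map $G'\to Q$. One of them contains $\sigma$. All their maps and automorphisms are $V$--homomorphisms commuting with maps to $Q$. They therefore induce resolutions
\[
G\to M(L_1)\to\dots\to M(L_r)\to M .
\]
The automorphism groups of the $M(L_i)$ obtained in this way are virtually modular, by Definition \ref{d:modular}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:MCG}]
We prove by induction on $j$ that, for every finitely presented $G$ and every $\ell$, the $(j,\ell)$--simple homomorphisms lie in finitely many resolutions from $G$ to $\Gamma$ with virtually modular $A_i$.

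For $j=0$ there are finitely many such homomorphisms, and each is a resolution with $r=0$. For $j\ge1$, apply Proposition \ref{p:step}, apply the inductive hypothesis to each of the groups $M$, and concatenate the resolutions.

The case $j=s$ covers all of $\Hom(G,\Gamma)$. Every member of a resolution is a homomorphism from $G$ to $\Gamma$, so the union is exactly $\Hom(G,\Gamma)$.
\end{proof}

\begin{rem}\label{r:support}
Each group $M(L)$ in these resolutions was constructed from a domain $Y$. Its automorphisms act trivially modulo the normal closure of $N_L=\ker(\hat L\to E)$. In the factorization of $\rho$ given by the proof, the remaining maps send $N_L$ into $\Gamma_Y$. In this sense the automorphisms are supported on the translates of $Y$. The domains occur in order of nonincreasing complexity.
\end{rem}

\begin{proof}[Proof of Corollary \ref{c:equations}]
Let $G$ be generated by the unknowns and by symbols for the coefficients, with the equations as relations. The solutions are the homomorphisms $G\to\Gamma$ with prescribed values on the coefficient symbols.

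These values are low for every $j$, once $\ell$ is large. In the proof of Proposition \ref{p:step}, write each of them as a single letter of $B$. Then every homomorphism in the resulting resolution sends the coefficient symbols to the same generators $[b]$ of $M$, and $\psi$ takes the prescribed values on these generators. So the induction can be carried out with prescribed values, and it produces resolutions consisting only of solutions.

For the last assertion, choose finite generating sets for all the groups in these resolutions, and let $F$ be the free group on their disjoint union. Lift each $\pi_i$, and each element of a finite symmetric generating set of each $A_i$, to an endomorphism of $F$ which kills the generators of the other groups. Let $\psi$ evaluate the generators of $\Gamma$ and kill the rest, and let the $x_i$ be the unknowns. The compositions described by a resolution form a product of single endomorphisms and finitely generated submonoids. The union $\mc R$ of these finitely many sets is rational.
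\end{proof}

\end{document}
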